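# The Miyaoka–Yau inequality and a sharp slope bound for Fano manifolds of Picard number one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Fano manifold of Picard number one, dimension $n$ and index $i$. We show that a destabilizing subsheaf of the tangent bundle, or of its canonical extension, has slope at most $1/2$ on a free rational curve of minimal degree. This bound is sharp. We deduce that if $i>n/2$ or $n\le 7$, then $T_X$ is stable and $X$ satisfies the Miyaoka–Yau inequality. For all other indices $i\ge2$ we improve J. Liu's lower bound for the second Chern class.

## 1. Introduction

Throughout, $X$ is a complex Fano manifold of dimension $n\ge2$ with $\operatorname{Pic}X=\mathbb ZH$, where $H$ is ample and $-K_X=iH$. Stability means slope stability with respect to $H$. Put
$$\kappa(X)=\frac{c_2(X)\cdot H^{n-2}}{H^n}.$$
The *canonical extension* is the extension $0\to\mathcal O_X\to\mathcal E\to T_X\to0$ defined by $c_1(X)\in H^1(X,\Omega_X^1)$. Consider the Bogomolov and Miyaoka–Yau inequalities
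$$\text{(B)}\quad \kappa(X)\ge\frac{n-1}{2n}\,i^2,\qquad\qquad \text{(MY)}\quad \kappa(X)\ge\frac{n}{2(n+1)}\,i^2 .$$
Inequality (B) holds if $T_X$ is semistable. The stronger inequality (MY) holds if $\mathcal E$ is semistable. However, Kanemitsu [Ka] showed that $T_X$ need not be semistable.

### Previous results

**Unconditional bounds.** For $n\ge7$, J. Liu [Li1, Theorem 1.1] proved
$$\kappa(X)\ge\frac{11n-16}{6n-6}\quad(i=2),\qquad\qquad \kappa(X)\ge\frac{i(i-1)}2\quad(3\le i\le n).\tag{1.1}$$
When $T_X$ is not semistable, his proof adds to the second bound the term
$$\frac{2n(i-1)-i^2}{2(n-1)(i-1)}<1.\tag{1.2}$$
H. Liu and J. Liu [LL] proved $\kappa>i^2/4$, allowing singularities. H. Liu [Li2, Theorem 4.2] refined this using $\mathcal E$. His constant is below $3/2$ for $i=2$ and below $(i^2+2i-1)/4$ for $i\ge3$.

**Stability of $T_X$.** The bundle $T_X$ is known to be stable in the following cases:

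- $i=1$ [Re], or $i\ge n-2$ [PW];
- $n\le5$ [PW, Hw1], with semistability for $n=6$ [Hw1];
- $i>(n+1)/2$ and $H$ is very ample [HM, Hw2].

The last result is sometimes quoted without very ampleness. We follow the statement in [Ka, Introduction].

**The inequality (MY).** It is known when $X$ is K-semistable (see [Ti, GKP]) and when $i=1$ [GKP, Wu, BZ]. Wu [Wu] showed that $\mathcal E$ is semistable if $T_X$ is stable and $i$ divides $n$ or $n+1$. Hisamoto and Iwai [HI] proved a version of (MY) with an error term depending on the delta invariant. For higher Picard number, (MY) already fails in dimension four [GKP, HI].

### New results

Let $d$ be the least $H$-degree of a free rational curve on $X$, and let $l=id$ be its anticanonical degree. Then $i\le l$, and $2\le l\le n+1$ by Mori's theorem [Ko, V.1.6].

**Theorem A.**

1. *If $2l\ge n+1$ (in particular if $i>n/2$), or if $n\le7$, then*
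$$c_2(X)\cdot H^{n-2}\ \ge\ \frac{n}{2(n+1)}\,c_1(X)^2\cdot H^{n-2},$$
*with equality if and only if $X\cong\mathbb P^n$.*
2. *If $3\le i\le n/2$, then*
$$\kappa(X)\ \ge\ \frac{i(i-1)}2+\frac{i+2}4-\frac2{n+5-2i}\ >\ \frac{i(i-1)}2+\frac i4 .$$
3. *If $i=2$ and $n\ge7$, then $\displaystyle\kappa(X)\ge\frac{15n-49}{8(n-3)}$.*
4. *Inequality* (B) *holds if $2l\ge n-1$, and also if $n\le10$.*

This strictly improves (1.1) for every $n\ge7$ and $2\le i\le n$.

- The constant in (1) is optimal.
- In (2), the gain over (1.1) exceeds $i/4$. This is more than half the distance from (1.1) to (MY).
- The gain in (2) also exceeds (1.2). This is clear for $i\ge4$, and for $i=3$ the difference is $(n-4)/(4n-4)$.
- In (3), the gain is $(n-5)(n+9)/\big(24(n-1)(n-3)\big)$.

We do not claim that (2) and (3) are optimal, and we do not decide whether (MY) holds for every $X$.

For a nonzero torsion-free sheaf $\mathcal G$ with $c_1(\mathcal G)=aH$, set
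$$\deg\mathcal G=ad,\qquad \mu(\mathcal G)=\deg\mathcal G/\operatorname{rk}\mathcal G .$$
Thus degrees are measured on a free rational curve of minimal degree. We have $\mu(T_X)=l/n$ and $\mu(\mathcal E)=l/(n+1)$.

**Theorem B.**

1. *If $T_X$ is not stable, then $\mu_{\max}(T_X)\le\frac12$. If $\mathcal E$ is not semistable, then $\mu_{\max}(\mathcal E)\le\frac12$. Both bounds are attained in infinitely many dimensions.*
2. *If $2l\ge n+1$ or $n\le7$, then $T_X$ is stable and $\mathcal E$ is semistable. If $2l=n$ or $n=8$, then $T_X$ is semistable.*

For comparison, when $d=1$ and $i\ge3$, the slope bound in [Li1] is $(i-2)/(i-1)$. Theorem B makes no assumption on the linear system $|H|$. Its main ingredient is the following dichotomy.

**Theorem C.** *Let $\pi\colon X\dashrightarrow Y$ be a dominant rational map to a projective variety of dimension $s$, with $0<s<n$. Let $\mathcal F\subset T_X$ be the saturated subsheaf generically equal to $\ker d\pi$, and let $\mathcal N=T_X/\mathcal F$. Then $\deg\mathcal N\ge2$, and*
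$$\mu(\mathcal F)\le\tfrac12\qquad\text{or}\qquad\deg\mathcal N\ge s+1 .$$

To prove it, suppose that $\mu(\mathcal F)>1/2$. A general free curve of degree $2d$ then deforms along $\mathcal F$ with two points fixed. It breaks into two free curves of degree $d$, each contained in a fibre of $\pi$. From this we deduce that the curves of degree $d$ through a general point already dominate $Y$.

Several ideas come from earlier work. Bend-and-break is due to Mori [Mo], and deformation along a foliation to Miyaoka [Mi]. Testing destabilizing foliations on minimal rational curves, and the bound $\deg\mathcal N\ge2$, appear in [Hw1, Li1]. For very ample $H$, the threshold $1/2$ is implicit in the use of Zak's theorem on tangencies in [HM, Hw2]. Our proof does not use that theorem. The use of $\mathcal E$ goes back to Tian [Ti], and its Harder–Narasimhan filtration is used in [Li2, HI].

## 2. Free rational curves

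A nonconstant map $f\colon\mathbb P^1\to X$ is *free* if $f^*T_X$ is nef. Its *degree* is $\deg f^*H$. For $k=1,2$, let $M_k$ be the quasi-projective scheme of free maps of degree $kd$. It may be disconnected, and each component is stable under reparametrization. We use the following standard facts [Ko, II.3 and II.7.6].

- **(F1)** $M_k$ is smooth, with tangent space $H^0(f^*T_X)$ at $f$. For every $u\in\mathbb P^1$, the evaluation map $\mathrm{ev}_u\colon M_k\to X$ is smooth.
- **(F2)** The maps avoiding a given closed subset of codimension at least two form a dense open subset of $M_k$. The same holds for free maps of any degree.
- **(F3)** There is a dense open subset of $X$ such that every nonconstant map $\mathbb P^1\to X$ of degree at most $2d$ meeting it is free.
- **(F4)** A chain of two free curves can be smoothed to a free curve. Thus, if $f,f'\in M_1$ and $f(\infty)=f'(0)$, then $(f(0),f'(\infty))$ lies in the closure of $\{(h(0),h(\infty)):h\in M_2\}$.

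Limits are taken in the Euclidean topology. For constructible sets, Euclidean and Zariski closures agree.

A nonconstant rational map $\phi\colon X\dashrightarrow\mathbb P^N$ is given by a subsystem of $|mH|$, with $m\ge1$, whose base locus $B$ has codimension at least two. If $f(\mathbb P^1)\not\subset B$, then $\phi\circ f$ extends to $\mathbb P^1$, and
$$\deg(\phi\circ f)^*\mathcal O(1)\le m\deg f^*H,\quad\text{with equality if $f$ avoids $B$.}\tag{2.1}$$

For $S\subset X\times Y$, write $S(x)\subset Y$ for the fibre over $x$.

**Lemma 2.1.** *Let $\pi\colon X\dashrightarrow Y$ be a dominant rational map to a projective variety, and let $S\subset X\times Y$ be closed. Suppose that $\pi(x)\in S(x)$ for general $x$. Suppose also that $S(f(0))=S(f(\infty))$ for general $f$ in some component $M$ of $M_1$. Then $S=X\times Y$.*

*Proof.* Give $S$ its reduced structure. Over a dense open subset of $X$ it is flat with reduced fibres. So $x\mapsto S(x)$ defines a rational map $\phi$ to a projective Hilbert scheme.

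Suppose that $\phi$ is nonconstant. By (F2) and (2.1), $\phi\circ f$ is nonconstant for some $f\in M$ avoiding the base locus. After reparametrizing, $\phi(f(0))\ne\phi(f(\infty))$. This is an open condition on $M$, so it contradicts the hypothesis.

Hence $S(x)$ is independent of the general point $x$. It contains $\pi(x')$ for all general $x'$, so it equals $Y$. ∎

## 3. Proof of Theorem C

Embed $Y\subset\mathbb P^N$, and let $m$ and $B$ be as in (2.1) for $\pi$. Let $Z$ be the union of $B$ and the locus where $\mathcal N$ is not locally free. It has codimension at least two.

Choose a dense open set $X^\circ\subset X\setminus Z$ as in (F3), on which $\pi$ is a smooth morphism to the smooth locus of $Y$. Put
$$M_k^\circ=\{f\in M_k:\ f\text{ avoids }Z,\ \ f(0),f(\infty)\in X^\circ\}.$$
This is a dense open subset of $M_k$.

Let $f\in M_1^\circ$. The bundle $f^*\mathcal N$ is nef, being a quotient of $f^*T_X$. By (2.1), $\pi\circ f$ is nonconstant, so the map $T_{\mathbb P^1}\to f^*\mathcal N$ is nonzero. Hence
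$$f^*\mathcal N\cong\bigoplus_{j=1}^s\mathcal O(b_j),\qquad b_1\ge2,\quad b_j\ge0\ \text{ for all } j.\tag{3.1}$$
In particular $\deg\mathcal N\ge2$.

Call $v\in M_1$ *vertical* if $v(\mathbb P^1)\not\subset B$ and $\pi\circ v$ is constant. Put $P_1=\{0\}$ and $P_2=\{0,\infty\}$.

**Lemma 3.1.** *Let $k\in\{1,2\}$, assume $k\mu(\mathcal F)>k-1$, and let $f\in M_k^\circ$. Then there are a point $z\in B$ and vertical maps $v_p\in M_1$, for $p\in P_k$, such that the image of $v_p$ contains both $f(p)$ and $z$.*

*If $k=1$, one can choose $v_0$ in the same connected component of $\mathrm{ev}_0^{-1}(f(0))\subset M_1$ as $f$.*

*Proof.* **Deformation.** Write $P=P_k$. For every $h\in M_k^\circ$, the subbundle $h^*\mathcal F\subset h^*T_X$ has slope $k\mu(\mathcal F)>k-1$. So it has a summand of degree at least $k$, and $H^0(h^*\mathcal F(-P))\ne0$. This space lies in the kernel of the differential of
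$$M_k^\circ\longrightarrow X^{k}\times\operatorname{Hom}(\mathbb P^1,\mathbb P^N),\qquad h\longmapsto(h|_P,\ \pi\circ h).$$
In characteristic zero it follows that this morphism is not generically finite on any component. Its fibre through $f$ therefore has positive dimension at $f$.

Put $g=\pi\circ f$. We obtain a smooth connected curve $T$ and a nonconstant family $(f_t)_{t\in T}$ in $M_k^\circ$, containing $f$, with
$$f_t|_P=f|_P,\qquad \pi\circ f_t=g .$$

Let $\overline T$ be the smooth compactification of $T$. The evaluation map $\mathbb P^1\times\overline T\dashrightarrow X$ is not a morphism. Otherwise it would contract $\{0\}\times\overline T$, hence all the numerically equivalent curves $\{u\}\times\overline T$, and the family would be constant.

Resolve this map by a sequence of point blow-ups $\Sigma\to\mathbb P^1\times\overline T$. Let $e\colon\Sigma\to X$ and $\mathrm{pr}\colon\Sigma\to\mathbb P^1$ be the resulting morphisms. Then
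$$\pi\circ e=g\circ\mathrm{pr}\quad\text{on }\Sigma\setminus e^{-1}(B).\tag{3.2}$$
Choose $t_0\in\overline T$ over which there is a point of indeterminacy. The fibre $\Sigma_{t_0}$ has $e^*H$-degree $kd$. It consists of the strict transform $\Gamma$ of $\mathbb P^1\times\{t_0\}$ and of exceptional curves. At least one exceptional curve is not contracted by $e$, so $e^*H\cdot\Gamma<kd$.

**The curve $\Gamma$ maps into $B$.** Suppose not. Then (3.2) and (2.1), applied to $e|_\Gamma$, give $\deg g^*\mathcal O(1)<mkd$. But $f$ avoids $B$, so $\deg g^*\mathcal O(1)=mkd$. Hence $e(\Gamma)\subset B$.

**Counting degrees.** For $p\in P$, let $R_p\subset\Sigma$ be the fibre over $(p,t_0)$. It is connected and meets $\Gamma$. It also meets the strict transform of $\{p\}\times\overline T$, which $e$ maps to the point $f(p)\notin B$. So $e(R_p)$ is connected, contains $f(p)$, and is not a point.

Therefore some component $E_p\cong\mathbb P^1$ of $R_p$ maps onto a curve through $f(p)\in X^\circ$. By (F3), the map $v_p=e|_{E_p}$ is free. So it has degree at least $d$.

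The $k$ curves $E_p$ are distinct, and $\Sigma_{t_0}$ has degree $kd$. Hence each $E_p$ has degree exactly $d$ and multiplicity one, and $e$ contracts every other component of $\Sigma_{t_0}$. In particular $e(\Gamma)$ is a point $z\in B$, and $z\in e(R_p)=e(E_p)$. By (3.2), $v_p$ is vertical.

**The last assertion.** Let $k=1$. A fibre of $\Sigma\to\overline T$ has canonical degree $-2$. Each component of a reducible fibre has canonical degree at least $-1$, with equality only for $(-1)$-curves. As $E_0$ has multiplicity one, the fibre contains a $(-1)$-curve other than $E_0$ as long as it is reducible.

We may therefore successively contract all components of $\Sigma_{t_0}$ except $E_0$. The result is a $\mathbb P^1$-bundle near $t_0$, and $e$ descends to it. Trivialize this bundle near $t_0$ so that the strict transform of $\{0\}\times\overline T$ is the zero section.

This gives a family in $\mathrm{ev}_0^{-1}(f(0))$. Its member at $t_0$ is a reparametrization of $v_0$. Its nearby members are reparametrizations of the $f_t$ by automorphisms fixing $0$. These automorphisms form a connected group, and the assertion follows. ∎

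Now assume $\mu(\mathcal F)>1/2$. We must show that $\deg\mathcal N\ge s+1$. For $k=1,2$, let $S_k\subset X\times Y$ be the closure of
$$\{(f(0),\pi(f(\infty))):\ f\in M_k,\ f(\infty)\notin B\}.$$
The closure is unchanged if we use only $f\in M_k^\circ$.

**Step 1: $S_2\subset S_1$.** Let $f\in M_2^\circ$ and $y=\pi(f(\infty))$. Take $z,v_0,v_\infty$ from Lemma 3.1, and parametrize $v_0$ so that $v_0(0)=f(0)$ and $v_0(\infty)=z$.

Choose points $z_j\in v_\infty(\mathbb P^1)\setminus B$ converging to $z$. Since $v_\infty$ is vertical, $\pi(z_j)=y$. The map $\mathrm{ev}_\infty\colon M_1\to X$ is a submersion at $v_0$. So for large $j$ there are $h_j\in M_1$ with $h_j(\infty)=z_j$ and $h_j\to v_0$. Then $(h_j(0),y)\in S_1$, and in the limit $(f(0),y)\in S_1$.

**Step 2: $S_1=X\times Y$.** Let $f\in M_1$ and $y\in S_1(f(\infty))$. Choose $h_j\in M_1$ with
$$h_j(\infty)\notin B,\qquad h_j(0)\to f(\infty),\qquad \pi(h_j(\infty))\to y .$$
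By (F1), for large $j$ there are $f_j\in M_1$ with $f_j(\infty)=h_j(0)$ and $f_j\to f$. By (F4) and Step 1,
$$(f_j(0),\pi(h_j(\infty)))\in S_2\subset S_1 .$$
In the limit, $y\in S_1(f(0))$. By symmetry, $S_1(f(0))=S_1(f(\infty))$ for every $f\in M_1$.

If $x=f(\infty)\notin B$, then $\pi(x)\in S_1(f(0))=S_1(x)$. Lemma 2.1 now gives $S_1=X\times Y$.

**Step 3: conclusion.** By Step 2 and generic smoothness, the map $M_1^\circ\to X\times Y$ given by $f\mapsto(f(0),\pi(f(\infty)))$ has surjective differential at some $f$. So the sections of $f^*T_X$ vanishing at $0$ generate the fibre of $f^*\mathcal N$ at $\infty$. Hence every $b_j$ in (3.1) is at least $1$. Since $b_1\ge2$, we get $\deg\mathcal N\ge s+1$. This proves Theorem C. ∎

## 4. A borderline case

The low-dimensional statements require us to exclude one case with $\mu(\mathcal F)=1/2$. We keep the notation of Section 3.

**Proposition 4.1.** *In the setting of Theorem C, suppose that $l=3$, $\operatorname{rk}\mathcal F=2$ and $\deg\mathcal F=1$. Then $n=3$.*

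*Proof.* Since $d$ divides $\deg\mathcal F$, we have $d=1$. Members of $M_1$ are birational onto their images, which we call *lines*.

Each nonempty fibre of $\mathrm{ev}_0\colon M_1\to X$ is smooth of pure dimension $l=3$. The connected two-dimensional group $G$ of automorphisms of $\mathbb P^1$ fixing $0$ acts freely on it.

Fix a component $M$ of $M_1$ and put $M_x=M\cap\mathrm{ev}_0^{-1}(x)$. Let $\nu$ be the degree over $\mathbb C(X)$ of the algebraic closure of $\mathbb C(X)$ in $\mathbb C(M)$. There is a dense open set $U\subset X^\circ$ such that, for $x\in U$:

- $M_x$ has exactly $\nu$ connected components;
- $\mathrm{ev}_0^{-1}(x)\setminus M_1^\circ$ has dimension at most two.

Vertical maps do not belong to $M_1^\circ$, by (2.1). So only finitely many vertical lines pass through any $x\in U$. Every component of $M_x$ meets $M_1^\circ$, and hence contains a vertical map by Lemma 3.1 with $k=1$.

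**Step 1: $\nu\le2$.** It suffices to find $x\in U$ lying on at most two vertical lines, each smooth at $x$. Indeed, each such line gives a single $G$-orbit in $\mathrm{ev}_0^{-1}(x)$.

Let $W^\circ$ be a connected component of a fibre of $\pi|_U$. It is a smooth surface. Let $W$ be a resolution of its closure in $X$ that is an isomorphism over $W^\circ$. The pullback $L$ of $H$ to $W$ is nef and big.

Choose $x\in W^\circ$ very general, so that every rational curve on $W$ through $x$ is free on $W$ [Ko, II.3.11]. The vertical lines through $x$ correspond to the rational curves $C\subset W$ through $x$ with $L\cdot C=1$.

For such a curve, freeness gives $-K_W\cdot C\ge2$. If this inequality were strict, $C$ would move with $x$ fixed, contradicting finiteness. So $-K_W\cdot C=2$, and adjunction gives $C^2=2p_a(C)$. The Hodge index theorem gives $C^2L^2\le1$. Hence $C$ is a smooth rational curve with $C^2=0$, and so it is a fibre of a $\mathbb P^1$-fibration of $W$.

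Suppose that there are three such curves $C_1,C_2,C_3$. They all contain $x$, and the Hodge index theorem gives
$$2\,(C_1\cdot C_2+C_1\cdot C_3+C_2\cdot C_3)\,L^2\le9 .$$
Thus $L^2=1$ and, after renumbering, $C_1\cdot C_2=1$. The two corresponding fibrations define a birational morphism $\beta\colon W\to\mathbb P^1\times\mathbb P^1$.

Factor $\beta$ into point blow-ups, and let $D_j$ be the total transforms of the exceptional curves. Then
$$L\equiv C_1+C_2-\sum m_jD_j,\qquad m_j=L\cdot D_j\ge0,\qquad\sum m_j^2=2-L^2=1 .$$
So exactly one $m_j$ equals $1$, and the others vanish. Let $w=\beta(D_j)$, and let $D_{j'}$ come from the first blow-up over $w$. Then $D_{j'}-D_j$ is effective, so $m_{j'}\ge m_j$, and therefore $j'=j$.

The fibres $C_1,C_2$ are irreducible, so $w$ lies on neither ruling through $\beta(x)$. Hence there are infinitely many smooth curves of bidegree $(1,1)$ through $w$ and $\beta(x)$. Their strict transforms are rational curves through $x$ of $L$-degree one. This contradicts finiteness, so $\nu\le2$.

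**Step 2: $\nu=1$.** If $\nu=2$, some nonsquare $h\in\mathbb C(X)$ becomes a square in $\mathbb C(M)$. Every prime divisor on $X$ is ample, so it meets the image of the smooth morphism $\mathrm{ev}_0\colon M\to X$. Its pullback to $M$ is thus nonempty and reduced.

It follows that $h$ has even order along every prime divisor. Since $\operatorname{Pic}X$ is torsion-free, $h$ is a square, a contradiction.

**Step 3: $Y$ is a curve.** We have $\deg\mathcal N=2$. So (3.1) gives $f^*\mathcal N\cong\mathcal O(2)\oplus\mathcal O^{s-1}$ for $f\in M_1^\circ$. Sections of this bundle vanishing at $0$ lie in $\mathcal O(2)$. Therefore the map
$$M_x\cap M_1^\circ\longrightarrow Y,\qquad f\longmapsto\pi(f(\infty))$$
has rank at most one. For $x\in U$ its source is irreducible, by Step 2.

Let $S\subset X\times Y$ be the closure of $\{(f(0),\pi(f(\infty))):f\in M\cap M_1^\circ\}$. For general $x$, the fibre $S(x)$ is then irreducible of dimension at most one. By reparametrization, it contains the curve $\pi(f(\mathbb P^1))$ for every $f\in M_x\cap M_1^\circ$. Thus, for general $f\in M$,
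$$S(f(0))=\pi(f(\mathbb P^1))=S(f(\infty)).$$
Lemma 2.1 gives $S=X\times Y$. So $\dim Y=1$ and $n=3$. ∎

## 5. Proof of Theorem B

We use two known results.

- For nonzero torsion-free sheaves, $\mu_{\min}$ is additive under tensor product modulo torsion. This follows from the tensor product theorem [HL, Theorem 3.1.4].
- Let $\mathcal F\subset T_X$ be saturated and closed under the Lie bracket, with $\mu_{\min}(\mathcal F)>0$. Then $\mathcal F$ is *algebraically integrable*: it is generically the kernel of $d\pi$ for a dominant rational map $\pi$ to a projective variety ([BM], [CP, Theorem 1.1]).

### The tangent bundle

Suppose that $T_X$ is not stable. Choose a saturated subsheaf $\mathcal F$ of rank $0<r<n$ with $\mu(\mathcal F)=\mu_{\max}(T_X)\ge l/n$. Put $\mathcal N=T_X/\mathcal F$ and $s=n-r$.

The sheaf $\mathcal F$ is semistable, and $\mu_{\max}(\mathcal N)\le\mu(\mathcal F)<2\mu(\mathcal F)$. So the $\mathcal O_X$-linear map $\mathcal F\otimes\mathcal F\to\mathcal N$ induced by the bracket vanishes. Hence $\mathcal F$ is algebraically integrable. Moreover,
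$$\deg\mathcal N\le\frac{sl}n\le\frac{s(n+1)}n<s+1 .$$
Theorem C therefore gives
$$\frac ln\le\mu_{\max}(T_X)\le\frac12,\qquad l=\deg\mathcal F+\deg\mathcal N\ge3 .$$
In particular $n\ge2l\ge6$, and $T_X$ is semistable if $n=2l$.

If $l=3$, then $\deg\mathcal F=1$ and $r\ge2$. Proposition 4.1 excludes $r=2$, so $3/n\le1/r\le1/3$, that is, $n\ge9$. Thus $n\ge8$ in all cases, and $n=8$ forces $n=2l$. This proves the assertions on $T_X$, apart from sharpness.

### The canonical extension

Identify $\mathcal E$ with the sheaf of differential operators of order at most one on $\mathcal O_X(H)$. The symbol map $\sigma\colon\mathcal E\to T_X$ sends commutators to Lie brackets.

The next lemma is the smooth case of a result in [Li2, §2].

**Lemma 5.1.** *We have $\mu_{\min}(\mathcal E)>0$.*

*Proof.* Let $\mathcal Q$ be a nonzero torsion-free quotient of $\mathcal E$. Since $X$ is rationally connected, there is a map $f\colon\mathbb P^1\to X$ with $f^*T_X$ ample [Ko, IV.3 and V.2]. By (F2), we may assume that $\mathcal Q$ is locally free along its image.

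The sequence $0\to\mathcal O\to f^*\mathcal E\to f^*T_X\to0$ does not split, because its class maps to $f^*c_1(X)\neq0$ in $H^1(\Omega^1_{\mathbb P^1})$. A surjection $f^*\mathcal E\to\mathcal O(b)$ with $b\le0$ would be nonzero on $\mathcal O$, and would therefore split the sequence. So $f^*\mathcal E$ is ample, and $\deg\mathcal Q>0$. ∎

**Lemma 5.2.** *Let $\mathcal F\subsetneq T_X$ be saturated and closed under the bracket, with $\deg(T_X/\mathcal F)\ne0$. Then the inclusion $\mathcal F\to T_X$ lifts to $\mathcal E$.*

*Proof.* Work first on the open set where $\mathcal N=T_X/\mathcal F$ is locally free. The bracket defines Bott's partial connection on $\mathcal N$ along $\mathcal F$. It induces one on $\det\mathcal N=\mathcal O_X(bH)$, where $b\ne0$.

Dividing the local connection forms by $b$ gives a partial connection on $\mathcal O_X(H)$. This is an $\mathcal O_X$-linear lift $\mathcal F\to\mathcal E$. It extends across codimension two because $\mathcal E$ is locally free. ∎

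**Proposition 5.3.** *Suppose that $\mathcal E$ is not semistable. Let $0=\mathcal E_0\subset\dots\subset\mathcal E_q=\mathcal E$ be its Harder–Narasimhan filtration, and let $r_j$ and $e_j$ be the rank and degree of $\mathcal E_j/\mathcal E_{j-1}$. Then*
$$0<\frac{e_q}{r_q}<\dots<\frac{e_1}{r_1}\le\frac12,\qquad e_q\ge2,\qquad 3\le l\le\frac n2 .$$
*If $l=3$, then $q=2$, $(e_1,e_2)=(1,2)$ and $3\le r_1<(n+1)/3$. In particular, $l=3$ implies $n\ge9$.*

*Proof.* All the $e_j$ are positive integers, by Lemma 5.1. Fix $0<j<q$ and put $\mathcal G=\mathcal E_j$. The commutator induces an $\mathcal O_X$-linear map $\mathcal G\otimes\mathcal G\to\mathcal E/\mathcal G$. It vanishes because $2\mu_{\min}(\mathcal G)>\mu_{\max}(\mathcal E/\mathcal G)$. So the saturation $\mathcal F$ of $\sigma(\mathcal G)$ in $T_X$ is closed under the bracket.

We claim that $\sigma|_{\mathcal G}$ is injective. Otherwise $\mathcal O_X\subset\mathcal G$, since $\mathcal G$ is saturated. Then $\mathcal G=\sigma^{-1}(\mathcal F)$, and $T_X/\mathcal F=\mathcal E/\mathcal G$ has positive degree. Lemma 5.2 gives $\mathcal G\cong\mathcal O_X\oplus\mathcal F$, which contradicts $\mu_{\min}(\mathcal G)>0$.

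So $\mathcal G\hookrightarrow\mathcal F$ is an inclusion of sheaves of the same rank. Hence $\deg\mathcal F\ge\deg\mathcal G$ and $\mu_{\min}(\mathcal F)>0$. In particular, $\mathcal F$ is algebraically integrable.

Put $s=n-\operatorname{rk}\mathcal F$. The sheaf $\mathcal E/\mathcal G$ has rank $s+1$ and slope less than $l/(n+1)\le1$. Thus
$$0<\deg(\mathcal E/\mathcal G)<s+1 .$$
This forces $s\ge1$. Since $\deg(T_X/\mathcal F)\le\deg(\mathcal E/\mathcal G)$, Theorem C gives
$$\mu(\mathcal G)\le\mu(\mathcal F)\le\tfrac12,\qquad \deg(\mathcal E/\mathcal G)\ge\deg(T_X/\mathcal F)\ge2 .$$
Taking $j=1$ gives $l/(n+1)<e_1/r_1\le1/2$, so $2l\le n$. Taking $j=q-1$ gives $e_q\ge2$, so $l\ge3$.

If $l=3$, it follows that $q=2$ and $\deg\mathcal G=\deg\mathcal F=1$. Also $n\ge6$ and $2\le r_1<(n+1)/3$. Proposition 4.1 excludes $r_1=2$. ∎

Proposition 5.3 gives the slope bound for $\mathcal E$. It also shows that if $\mathcal E$ is not semistable, then $n\ge2l$ and $n\ge8$.

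### Sharpness

For $k\ge4$, let $X$ be Pasquier's horospherical manifold of type $(B_k,\omega_{k-1},\omega_k)$. We use its description in [Ka, §2.2].

It has dimension $k(k+3)/2$ and index $k+2$. A blow-up of $X$, with exceptional divisor $E$, is a $\mathbb P^2$-bundle over a Fano manifold $Y$ of Picard number one and index $k+1$. The pullback of $H$ restricts to $\mathcal O(1)$ on the fibres, and the ample generator of $\operatorname{Pic}Y$ pulls back to $H-E$.

Thus $d=1$, and the sheaf $\mathcal F$ associated with $X\dashrightarrow Y$ has rank $2$ and degree $(k+2)-(k+1)=1$. For $k\ge4$ we have $\mu(\mathcal E)<\mu(T_X)<1/2$. So $\mathcal F$ destabilizes $T_X$, and by Lemma 5.2 it also destabilizes $\mathcal E$. Both maximal slopes therefore equal $1/2$. This completes the proof of Theorem B. ∎

## 6. Proof of Theorem A

Put
$$\gamma=i^2-2\kappa(X)=\frac{2\operatorname{ch}_2(\mathcal E)\cdot H^{n-2}}{H^n}.$$
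Let $\mathcal G$ be a semistable torsion-free sheaf of rank $r$ with $c_1(\mathcal G)=aH$. Bogomolov's inequality [HL, Theorem 7.3.1] says that
$$2\operatorname{ch}_2(\mathcal G)\cdot H^{n-2}\le\frac{a^2}{r}H^n .$$
So if $\mathcal E$ is semistable, then $\gamma\le i^2/(n+1)$, which is (MY). Otherwise, in the notation of Proposition 5.3, additivity of $\operatorname{ch}_2$ gives
$$d^2\gamma\le\sum_{j=1}^q\frac{e_j^2}{r_j}.\tag{6.1}$$

**Lemma 6.1.** *Let $a_1,\dots,a_q$ and $r_1,\dots,r_q$ be positive numbers with sums $A$ and $R$, and suppose that $a_q/r_q$ is the least of the ratios $a_j/r_j$. Let $b,c>0$ satisfy $a_q\ge b$ and $r_j\ge ca_j$ for all $j$. Then*
$$\sum_j\frac{a_j^2}{r_j}\le\frac{A-b}c+\frac{b^2}{R-c(A-b)}.$$

*Proof.* Put $\varepsilon_j=r_j-ca_j\ge0$ and $\varepsilon=\sum\varepsilon_j=R-cA$. For every $j$,
$$\frac{a_j}{r_j}\ge\frac{a_q}{ca_q+\varepsilon_q}\ge\frac b{cb+\varepsilon}.$$
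Hence
$$\sum_j\frac{a_j^2}{r_j}=\frac1c\Big(A-\sum_j\varepsilon_j\frac{a_j}{r_j}\Big)\le\frac1c\Big(A-\frac{b\varepsilon}{cb+\varepsilon}\Big)=\frac{A-b}c+\frac{b^2}{cb+\varepsilon}.\qquad∎$$

Suppose that $\mathcal E$ is not semistable. By Proposition 5.3, the lemma applies with $a_j=e_j$ and $b=c=2$. This gives
$$d^2\gamma\le\frac{l-2}2+\frac4{n+5-2l}.\tag{6.2}$$
If $d\ge2$, then $n\ge2l\ge4i$. In that case the lemma also applies to the integers $a_j=e_j/d$, with $b=1$ and $c=4$, and gives
$$\gamma\le\frac{i-1}4+\frac1{n+5-4i}.\tag{6.3}$$

**Proof of (1).** By Theorem B, $\mathcal E$ is semistable, so (MY) holds.

Suppose that equality holds. Then $\mathcal E$ is semistable and its discriminant has zero intersection with $H^{n-2}$. By [Na, Theorem IV.4.1], the $\mathbb Q$-twist of $\mathcal E$ by $-c_1(\mathcal E)/(n+1)$ is nef. So $\mathcal E$ is ample, and so is its quotient $T_X$. Mori's theorem [Mo] gives $X\cong\mathbb P^n$. Conversely, equality holds for $\mathbb P^n$.

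**Proof of (2).** The claim is equivalent to
$$\gamma\le\frac{i-2}2+\frac4{n+5-2i}.$$
If $\mathcal E$ is semistable, this follows from the Cauchy–Schwarz inequality
$$\frac{i^2}{n+1}\le\frac{(i-2)^2}{2(i-2)}+\frac{2^2}{n+5-2i}.$$
If $\mathcal E$ is not semistable, there are three cases.

- If $d=1$, the claim is (6.2).
- If $d\ge2$ and $i\ge4$, then (6.3) gives $\gamma\le i/4\le(i-2)/2$.
- If $d\ge2$ and $i=3$, then $n\ge12$, and (6.3) gives $\gamma\le\frac12+\frac1{n-7}\le\frac12+\frac4{n-1}$.

**Proof of (3).** The claim is equivalent to $\gamma\le\frac14+\frac1{n-3}$. If $\mathcal E$ is semistable, it follows from $\frac4{n+1}\le\frac14+\frac1{n-3}$. Otherwise $2d=l\ge3$, so $d\ge2$, and the claim is (6.3).

**Proof of (4).** We must show that $d^2\gamma\le l^2/n$. We may assume that $\mathcal E$ is not semistable. Then $l\ge3$ and $\delta=n-2l\ge0$. Rewriting (6.2), we have
$$d^2\gamma\le\frac l2-\frac{\delta+1}{\delta+5},\qquad\text{while}\qquad\frac{l^2}n=\frac l2-\frac{l\delta}{2n}.$$
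So it suffices to have $\frac{l\delta}{2n}\le\frac{\delta+1}{\delta+5}$. This holds for $\delta\le1$, since $l/n\le1/2$. It also holds for $(n,l)=(10,4)$, where it reads $2/5\le3/7$.

For $n\le10$, only the case $l=3$ remains. Proposition 5.3 then gives $n\in\{9,10\}$ and $r_1=3$. By (6.1),
$$d^2\gamma\le\frac13+\frac4{n-2}\le\frac9n$$
for both values of $n$. This completes the proof of Theorem A. ∎
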